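\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}

\begin{document}

\title[Vandermonde currents in transcendental classes]{Vandermonde currents in transcendental classes, Fekete points and Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

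\begin{abstract}
The Vandermonde determinants of a big line bundle underlie both the theory of Fekete points and Berman's probabilistic construction of K\"ahler--Einstein metrics. Since they are built from holomorphic sections, they do not exist for transcendental classes. In this paper we find a replacement for them in an arbitrary big $(1,1)$-class $\alpha$ on a compact K\"ahler manifold $X$, namely the closed positive currents on $X^N$ that are as singular as possible along the partial diagonals. The first main result determines the optimal size of these singularities as $N\to\infty$, in terms of the volume of $\alpha$. We then show that every asymptotically optimal sequence of currents behaves like a sequence of Vandermonde determinants. Its Fekete points equidistribute towards the equilibrium measure, its transfinite diameter is given by the Monge--Amp\`ere energy, and its Gibbs measures satisfy a large deviation principle. Moreover, averaging the currents over all variables but one solves the Calabi--Yau equation in the limit. This applies for instance to every K\"ahler class on every K3 surface, projective or not.
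\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vandermonde determinants}

Let $L$ be a big line bundle on a projective manifold $X$ of dimension $n$, and let $s_1,\dots,s_N$ be a basis of $H^0(X,mL)$. The \emph{Vandermonde determinant} $\det(s_i(x_j))$ is a holomorphic section of $(mL)^{\boxtimes N}$ over $X^N$, whose zero divisor is independent of the basis.

As $m\to\infty$ these determinants recover the Monge--Amp\`ere operator of $c_1(L)$. Berman--Boucksom \cite{BB} showed that their maxima over compact sets converge, after normalization, to the Monge--Amp\`ere energy. Berman--Boucksom--Witt Nystr\"om \cite{BBWN} showed that the maximizing configurations, the \emph{Fekete points}, equidistribute towards the equilibrium measure. Berman \cite{Ber17,Ber18} used powers of the determinants as probability densities on $X^N$, and obtained (twisted) K\"ahler--Einstein metrics from the resulting random points.

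The energy, the equilibrium measure and the Monge--Amp\`ere equations all make sense for any big class $\alpha\in H^{1,1}(X,\mathbb{R})$ on any compact K\"ahler manifold. The determinants do not. A very general K3 surface, for example, has no nontrivial line bundles at all. Is there still an object on $X^N$, defined in terms of the complex structure and the class alone, that does their job?

We will see that there is.

\subsection{Repulsive currents}

From now on $X$ is a connected compact K\"ahler manifold of dimension $n\geq1$, and $\alpha$ is a big class with volume $V:=\vol(\alpha)$. On $X^N$ we have the big class $\alpha_N:=\sum_i\mathrm{pr}_i^*\alpha$. For $I\subseteq\{1,\dots,N\}$ with $|I|\geq2$ we also have the partial diagonal
$$\Delta_I:=\{\x=(x_1,\dots,x_N): x_i=x_j \text{ for all } i,j\in I\}.$$
The generic Lelong number of a current $T$ along $\Delta_I$ is denoted by $\nu(T,\Delta_I)$.

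\begin{definition}
Let $t\geq0$ and $1\leq k<N$ be real numbers. A closed positive current $T\in\alpha_N$ is \emph{$(t,k)$-repulsive} if
$$\nu(T,\Delta_I)\geq t(|I|-k)\qquad\text{whenever } |I|>k.$$
The supremum of all $t$ for which such a current exists is the \emph{repulsion threshold} $\tau_{N,k}(\alpha)$.
\end{definition}

Thus in a collision, each point beyond the $k$th contributes $t$ to the singularity. By weak compactness and the semicontinuity of Lelong numbers, the threshold is finite and attained. Averaging over permutations, we see that it is attained by a symmetric current.

The basic example is $T=\frac1m[\det(s_i(x_j))=0]$, with $\alpha=c_1(L)$. Expand the determinant at a point of $\Delta_I$ in the variables $z_i\in\mathbb{C}^n$, $i\in I$. By antisymmetry a monomial $\prod_{i\in I}z_i^{\gamma_i}$ can only occur if the multi-indices $\gamma_i$ are distinct. For every integer $d\geq1$ we then have
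$$\sum_{i\in I}|\gamma_i|\geq d|I|-\sum_{\gamma\in\mathbb{N}^n}(d-|\gamma|)_+=d|I|-\binom{d+n}{n+1}.$$
So $T$ is $(t,k)$-repulsive with $t=d/m$ and $k=\frac1d\binom{d+n}{n+1}$. Take $d=\lfloor\sqrt m\rfloor$. Since $N\sim Vm^n/n!$ and $k\sim d^n/(n+1)!$, we get
\begin{equation}\label{optimal}
t\to0\qquad\text{and}\qquad\frac{Nt^n}{(n+1)k}\to V.
\end{equation}

Our first result says that no current can do asymptotically better than this, and that the same amount of repulsion is available in every big class.

\begin{thmA}
If $k=k_N$ satisfies $k_N/\log N\to\infty$ and $k_N/N\to0$, then
$$\lim_{N\to\infty}\frac{N\,\tau_{N,k}(\alpha)^n}{(n+1)k}=\vol(\alpha).$$
\end{thmA}

Some lower bound on $k$ is needed. On $\mathbb{P}^1$ with $V=1$ we have $\tau_{N,1}=1/(N-1)$, which gives the limit $1/2$. We do not know whether it is enough that $k_N\to\infty$.

\subsection{Vandermonde sequences and Fekete points}

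\begin{definition}
A \emph{Vandermonde sequence} for $\alpha$ is a sequence of symmetric $(t_N,k_N)$-repulsive currents $T_N\in\alpha_N$, with $N$ running through a sequence of integers tending to infinity, such that $(t,k)=(t_N,k_N)$ satisfies \eqref{optimal}.
\end{definition}

By Theorem A every big class has Vandermonde sequences. One can for instance let $T_N$ be any symmetric current attaining $\tau_{N,\sqrt N}(\alpha)$. These currents need not be unique, and we have no closed formula for them. However, the results below hold for every choice.

Fix a Vandermonde sequence and a smooth form $\theta\in\alpha$. Put $\theta_N:=\sum_i\mathrm{pr}_i^*\theta$ and write
$$T_N=\theta_N+dd^c\Phi_N,\qquad\sup_{X^N}\Phi_N=0.$$
Let $K\subseteq X$ be compact and non-pluripolar, and let $f$ be a continuous function on $K$. We define
$$F_N(K,f):=\frac1N\max_{\x\in K^N}\Big(\Phi_N(\x)-\sum_{i=1}^Nf(x_i)\Big),$$
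and we call a maximizer $\x$ a \emph{Fekete configuration} for $(K,f)$. The empirical measure of a configuration is $\delta_{\x}:=\frac1N\sum_i\delta_{x_i}$.

Let $P_K(f)$ be the upper semicontinuous regularization of the supremum of all $\theta$-psh functions that are $\leq f$ on $K$. Let $\MA$ and $E$ denote the normalized Monge--Amp\`ere operator and energy (see Section \ref{Sec:prel}).

\begin{thmB}
For every Vandermonde sequence,
$$\lim_{N\to\infty}F_N(K,f)=-E(P_K(f)).$$
Moreover, if $\x^{(N)}$ are Fekete configurations for $(K,f)$, then $\delta_{\x^{(N)}}$ converges weakly to the equilibrium measure $\MA(P_K(f))$.
\end{thmB}

For determinants this is the content of \cite{BB,BBWN}. Theorem B shows that those results depend only on the orders of vanishing along the diagonals.

\subsection{Calabi--Yau metrics}

Let $\mu$ be a smooth positive volume form on $X$ of mass one. There is a unique closed positive current $S_\mu\in\alpha$ with
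$$\langle S_\mu^n\rangle=V\mu,$$
see \cite{BEGZ}. When $\alpha$ is K\"ahler, $S_\mu$ is the K\"ahler form given by Yau's theorem \cite{Yau}. It can be recovered from a Vandermonde sequence by a linear operation.

\begin{thmC}
For every Vandermonde sequence, the averaged currents
$$S_N:=(\mathrm{pr}_1)_*\big(T_N\wedge\mathrm{pr}_2^*\mu\wedge\dots\wedge\mathrm{pr}_N^*\mu\big)
=\theta+dd^c\int_{X^{N-1}}\Phi_N(\,\cdot\,,\x')\,d\mu^{\otimes(N-1)}(\x')$$
converge weakly to $S_\mu$.
\end{thmC}

\begin{corA}
Suppose that $X$ has a nowhere vanishing holomorphic $n$-form $\Omega$, and let $\mu$ be the probability measure proportional to $i^{n^2}\Omega\wedge\overline\Omega$. Let $\alpha$ be any K\"ahler class, and let $T_N$ be symmetric currents attaining $\tau_{N,\sqrt N}(\alpha)$. Then $S_N$ converges weakly to the Ricci-flat K\"ahler form in $\alpha$.
\end{corA}

We can also sample points at random. For $\beta>0$ consider the Gibbs measure
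$$\mathbb{P}_N:=Z_N^{-1}e^{\beta\Phi_N}\mu^{\otimes N},\qquad Z_N:=\int_{X^N}e^{\beta\Phi_N}d\mu^{\otimes N},$$
and write $\rho_N\mu$ for its first marginal. Let $\varphi_\beta$ be the solution of $\MA(\varphi_\beta)=e^{\beta\varphi_\beta}\mu$. We denote by $E^*$ the pluricomplex energy of a measure, and by $\Ent_\mu$ the entropy relative to $\mu$.

\begin{thmD}
For every Vandermonde sequence, the laws of $\delta_{\x}$ under $\mathbb{P}_N$ satisfy a large deviation principle with speed $N$ and rate function
$$\beta E^*+\Ent_\mu-\min(\beta E^*+\Ent_\mu).$$
The rate function vanishes only at $\MA(\varphi_\beta)$, and $\beta^{-1}\log\rho_N\to\varphi_\beta$ in $L^1(X)$.
\end{thmD}

When $\alpha$ is K\"ahler, $\omega_\beta:=\theta+dd^c\varphi_\beta$ solves the twisted K\"ahler--Einstein equation $\mathrm{Ric}(\omega_\beta)=-\beta\omega_\beta+\beta\theta+\mathrm{Ric}(\mu)$.

\subsection{On the proof of Theorem A}

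There are four steps. The first gives the upper bound for the threshold, and the other three construct repulsive currents.

\subsubsection*{Step 1: The density bound}
Suppose that $\x$ maximizes the potential of a repulsive current. If too many of the $x_i$ were close to one point, then dilating that cluster would increase the potential. This bounds the local density of the points. They all lie in the contact set of an envelope, whose Monge--Amp\`ere mass is $V$, and the upper bound follows.

\subsubsection*{Step 2: Collisions at one point}
Fix a general point $p\in X$. Let $h_p(x)$ be the largest Lelong number at $p$, up to $t$, of a $\theta$-psh function $u\leq0$ with $u(x)=0$. For $s\leq t$, the set where $h_p<s$ has equilibrium measure at most $s^n/V$. By the law of large numbers, all but an exponentially small fraction of the configurations then satisfy
$$\sum_{i\in I}h_p(x_i)\geq t(|I|-k)\qquad\text{for all } I.$$
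This yields a potential on $X^N$ with the required singularities for collisions at $p$, and with nearly full contact set.

\subsubsection*{Step 3: Collisions at many points}
Singularities can be imposed simultaneously as long as the losses of contact set add up to less than one. Each loss in Step 2 is exponentially small in $k$, so we can treat a very fine net of points $p$ at once.

\subsubsection*{Step 4: From a net to the diagonals}
A second dilation argument shows that Lelong numbers over a fine net propagate, with a negligible error, to the whole diagonal.

\subsection{On the proofs of Theorems B, C and D}

For a Vandermonde sequence the density bound of Step 1 must be an equality. This gives equidistribution for smooth weights on $X$. Integrating along a segment of weights gives the limit of $F_N$, and the rest of Theorem B follows by approximation.

Theorems C and D both rest on the convergence of the mean energy $\frac1N\int\Phi_N\,d\sigma^{\otimes N}$ to $-E^*(\sigma)$, which we deduce from Theorem B using a heat kernel. For Theorem C we need to differentiate this limit in $\sigma$. That is possible because the positivity of $T_N$ in all variables jointly makes the mean energies semiconvex, uniformly in $N$.

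\subsection{Related work}

\subsubsection{Point processes}
For the determinants of a line bundle, Theorem D is due to Berman \cite{Ber17,Ber18}. His proof goes through a submean inequality on $X^N/\mathfrak{S}_N$. We also use a submean inequality, but only to control mean energies, and then follow the variational method of Messer--Spohn \cite{MS}. For determinants, the formula in Theorem C was proposed by Berman \cite[Section 6.1]{Ber17}, who later related it to a zero-free property of partition functions \cite{Ber23}. Recent extensions of the probabilistic approach, to coupled equations \cite{AN} and to Stein manifolds \cite{Eum}, are again built from holomorphic sections. To our knowledge, no version of Fekete points or of these Gibbs measures was known for general transcendental classes when $n\geq2$.

\subsubsection{Transcendental classes}
Several other constructions with sections do have transcendental counterparts. There are approximately holomorphic sections \cite{Pop}, Berman's Monge--Amp\`ere substitute for the Bergman kernel \cite{Ber19}, and transcendental Okounkov bodies \cite{DRWXZ}. In Step 2 we use Witt Nystr\"om's formula \cite{WN} for the derivative of the volume in the direction of a divisor. Differentiability in all directions has since been proved by Tosatti \cite{Tos}.

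\subsubsection{Auxiliary functions and envelopes}
Using the law of large numbers to find very singular objects on a high power $X^N$ is a classical idea in Diophantine approximation, going back to Roth's auxiliary polynomial. See Faltings--W\"ustholz \cite{FW} for a general form. Here Monge--Amp\`ere mass takes the place of dimension. The function $h_p$ is a truncation of the exhaustion function studied by Ross--Witt Nystr\"om \cite{RWN}. The lemma in Step 3 is a contact set version of a result of Darvas--Di Nezza--Lu \cite{DDL21}.

\subsubsection{Quantum Hall states}
In dimension one, the orders of vanishing of a wave function along the partial diagonals are known as its pattern of zeros \cite{WW}. Step 1 is in the spirit of the incompressibility estimates for the Laughlin state \cite{LRY}, which are proved by electrostatic methods.

\section{Preliminaries}\label{Sec:prel}

We fix a K\"ahler form $\omega$ on $X$, with distance function $d$. We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and Lelong numbers are normalized so that $\nu(\log|z|^2,0)=1$. If $q$ is a positive definite Hermitian form on $\mathbb{C}^n$, then $\{q<s\}$ has mass $s^n$ for $(dd^cq)^n$. Hence
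\begin{equation}\label{ball}
\int_{\mathbb{C}^n}(t-q)_+\,(dd^cq)^n=\frac{t^{n+1}}{n+1}.
\end{equation}
General references for this section are \cite{BEGZ,GZ}.

\subsection{Quasi-psh functions}

The set of $u\in\PSH(X,\theta)$ with $\sup u=0$ is compact in $L^1$ and bounded in $L^2$. So if $\mu$ is a smooth positive volume form, there is a constant $C$ such that
\begin{equation}\label{L2}
\Big|\int_Xu\,(\rho-\rho')\,d\mu\Big|\leq C\|\rho-\rho'\|_{L^2(\mu)}
\end{equation}
for all $u\in\PSH(X,\theta)$ and all probability densities $\rho,\rho'\in L^2(\mu)$.

If $u\leq0$ is $\theta$-psh and $\nu(u,p)\geq s$, then $u\leq s\log|z|^2+C$ in a fixed chart centered at $p$, with $C$ independent of $u$. Lower bounds on Lelong numbers therefore pass to regularized suprema of families of nonpositive $\theta$-psh functions.

\subsection{Envelopes and contact sets}

We write $\MA(u):=V^{-1}\langle(\theta+dd^cu)^n\rangle$ for the normalized non-pluripolar Monge--Amp\`ere measure. It is a probability measure when $u$ has minimal singularities. For a function $f$ on $X$, we let $P(f)$ be the largest $\theta$-psh function that is $\leq f$.

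We need the following special case of a theorem of Di Nezza--Trapani \cite{DNT}.

\begin{theorem}\label{DNT}
If $f$ is smooth, $u\in\PSH(X,\theta)$ and $u\leq f$, then
$$\one_{\{u=f\}}\MA(u)=V^{-1}\one_{\{u=f\}}(\theta+dd^cf)^n.$$
\end{theorem}

For smooth $f$, the envelope $P(f)$ has minimal singularities and the contact set $D_f:=\{P(f)=f\}$ is closed. The submean inequality shows that $\theta+dd^cf\geq0$ at every point of $D_f$. By balayage \cite{BT}, $\MA(P(f))$ is carried by $D_f$. Thus
\begin{equation}\label{muf}
\mu_f:=\MA(P(f))=V^{-1}\one_{D_f}(\theta+dd^cf)^n
\end{equation}
is a probability measure. Taking $f=0$, we get for every $\theta$-psh function $u\leq0$ that
\begin{equation}\label{contact}
\MA(u)(\{u=0\})=\mu_0(\{u=0\}).
\end{equation}

If $u_1,\dots,u_M$ have minimal singularities and $w:=P(\min_au_a)$, then by \cite[Lemma 3.7]{DDL18} and induction,
\begin{equation}\label{roof}
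\MA(w)\leq\sum_{a=1}^M\one_{\{w=u_a\}}\MA(u_a).
\end{equation}

Finally, for $(K,f)$ as in the introduction, $P_K(f)$ is $\theta$-psh with minimal singularities. It is $\leq f$ on $K$ outside a pluripolar set.

\subsection{Energy}

For $u$ with minimal singularities, put
$$E(u):=\frac{1}{(n+1)V}\sum_{j=0}^n\int_X(u-P(0))\,\big\langle(\theta+dd^cu)^j\wedge(\theta+dd^cP(0))^{n-j}\big\rangle.$$
The functional $E$ is increasing, $E(P(0))=0$ and $E(u+c)=E(u)+c$. Among functions with minimal singularities it is continuous along sequences that decrease, or increase almost everywhere. It also satisfies $E(u)-E(v)\leq\int(u-v)\MA(v)$. See \cite{BEGZ,BB}.

Combining the last inequality with \eqref{muf}, we get for smooth $f$ and $g$ that
$$\int(g-f)\,d\mu_g\leq E(P(g))-E(P(f))\leq\int(g-f)\,d\mu_f.$$
If $g\to f$ uniformly, then $P(g)\to P(f)$ uniformly, so $\mu_g\to\mu_f$ weakly. We recover the formula of \cite{BB}: on each finite dimensional space of smooth functions, $E\circ P$ is of class $C^1$ and
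\begin{equation}\label{diff}
\frac{d}{ds}\Big|_{s=0}E(P(f+sh))=\int_Xh\,d\mu_f.
\end{equation}

The pluricomplex energy of a probability measure $\sigma$ is
\begin{equation}\label{Estar}
E^*(\sigma):=\sup_{g\in C(X)}\Big(E(P(g))-\int g\,d\sigma\Big)=\sup_u\Big(E(u)-\int u\,d\sigma\Big),
\end{equation}
where $u$ runs over the $\theta$-psh functions with minimal singularities. The two suprema agree because $P(g)\leq g$, and because $u$ is a decreasing limit of continuous functions. When finite, $E^*(\sigma)$ differs from the energy used in \cite{BBGZ} by the finite number $\int P(0)\,d\sigma$. The following is part of the variational theory of \cite[Section 4]{BBGZ}.

\begin{theorem}\label{var}
If $E^*(\sigma)<\infty$, then $\sigma$ does not charge pluripolar sets, and a function $u$ with minimal singularities attains the second supremum in \eqref{Estar} if and only if $\MA(u)=\sigma$.
\end{theorem}

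Since $E(u)\leq\sup u$, measures with $L^2$ density have finite energy. By \eqref{L2}, $E^*$ is Lipschitz with respect to the $L^2$ norm of the density.

We also use the existence theorems of \cite{BEGZ}. For a smooth positive volume form $\mu$, the equation $\MA(\varphi)=e^{\beta\varphi}\mu$ with $\beta>0$ has a unique solution with minimal singularities. If $\mu$ has mass one, then so does $\MA(\varphi)=\mu$, up to an additive constant.

\subsection{The derivative of the volume}

The volume is a continuous function on $H^{1,1}(X,\mathbb{R})$, which vanishes outside the big cone \cite{Bou}. The \emph{K\"ahler locus} of a big class consists of the points near which some K\"ahler current with analytic singularities in the class is smooth. It is open and dense. We need the following result of Witt Nystr\"om \cite[Theorem C]{WN}.

\begin{theorem}\label{WN}
Let $\gamma$ be a big class on a compact K\"ahler manifold $Z$ of dimension $n$, and let $Y$ be a smooth hypersurface which meets the K\"ahler locus of $\gamma$. Then $s\mapsto\vol(\gamma+s\{Y\})$ is differentiable at $0$, with derivative $n\vol_{Z|Y}(\gamma)$.
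\end{theorem}

Here $\vol_{Z|Y}$ is the restricted volume. The only property of it that we use is $\vol_{Z|Y}(\gamma)\leq\vol(\gamma|_Y)$.

\section{Dilating a cluster}

The following version of the Schwarz lemma is used in both Step 1 and Step 4.

Let $\vartheta$ be a smooth closed real $(1,1)$-form on $X$, and let $\vartheta_N:=\sum_i\mathrm{pr}_i^*\vartheta$. Let $B\subseteq X$ be a coordinate ball, and $q$ a positive definite Hermitian form with $\vartheta\leq dd^cq$ on $B$. Suppose that $p\in B$, that $\x\in X^N$, and that $x_i\in B$ for $i\in I$. For $\zeta\in\mathbb{C}$, let $\x(\zeta)$ be the configuration obtained by replacing $x_i$ with $p+\zeta(x_i-p)$ for each $i\in I$.

\begin{lemma}\label{dilation}
Let $R>1$, and assume that the dilated points stay in $B$ for $|\zeta|\leq R$. Let $\Psi$ be $\vartheta_N$-psh, with $\Psi(\x)>-\infty$ and $\nu(\Psi,\x(0))\geq a\geq0$. Then
$$\max_{|\zeta|=R}\Psi(\x(\zeta))\geq\Psi(\x)+a\log R^2-(R^2-1)\sum_{i\in I}q(x_i-p).$$
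\end{lemma}

\begin{proof}
The function $g(\zeta):=\Psi(\x(\zeta))+|\zeta|^2\sum_{i\in I}q(x_i-p)$ is subharmonic near $\{|\zeta|\leq R\}$ and finite at $\zeta=1$. Its Lelong number at $0$ is at least $a$. So $g-a\log|\zeta|^2$ extends subharmonically across $0$, and the maximum principle gives
$$g(1)\leq\max_{|\zeta|=R}g-a\log R^2.\qedhere$$
\end{proof}

\section{Step 1: The density bound}

\begin{proposition}\label{density}
Let $\theta_N+dd^c\Phi_N$ be $(t_N,k_N)$-repulsive currents with
$$t_N\to0,\qquad\frac{Nt_N^n}{(n+1)k_N}\to W\in(0,\infty).$$
Let $f$ be smooth, and let $\x^{(N)}$ maximize $\Psi_N:=\Phi_N-\sum_if(x_i)$ on $X^N$. Then every weak limit point $\sigma$ of $\delta_{\x^{(N)}}$ satisfies $W\sigma\leq V\mu_f$.
\end{proposition}

\begin{proof}
We drop the index $N$ from $\x^{(N)}$, $t_N$ and $k_N$.

Freeze all variables of $\Phi_N$ at $\x$, except the $i$th. After adding a constant we get a $\theta$-psh function which is $\leq f$, with equality at $x_i$. So $x_i\in D_f$ for all $i$, and $\sigma$ is supported on $D_f$.

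Now let $B$ be a coordinate ball, and $q$ a positive definite Hermitian form with $\theta+dd^cf\leq dd^cq$ on $B$. Take open sets $A\Subset A'\Subset B$. We claim that for large $N$,
\begin{equation}\label{pauli}
\sum_{x_i\in B}\big(t-q(x_i-p)\big)_+\leq tk\qquad\text{for all } p\in A'.
\end{equation}
Let $I$ be the set of indices that contribute a nonzero term. If $|I|\leq k$ the claim is trivial. Otherwise we apply Lemma \ref{dilation} to $\Psi_N$, with $\vartheta=\theta+dd^cf$ and $a=t(|I|-k)$. This is allowed for $1<R\leq2$ when $N$ is large, uniformly in $p$, because $t\to0$ and $\x(0)\in\Delta_I$. Since $\x$ is a maximizer we get
$$a\log R^2\leq(R^2-1)\sum_{i\in I}q(x_i-p).$$
Letting $R\to1$ gives $t(|I|-k)\leq\sum_{i\in I}q(x_i-p)$, which is \eqref{pauli}.

Integrate \eqref{pauli} over $p\in A'$ against $(dd^cq)^n$. For large $N$, each $x_i\in A$ contributes the full integral \eqref{ball}. Hence
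$$\delta_{\x}(A)\leq\frac{(n+1)k}{Nt^n}\int_{A'}(dd^cq)^n.$$
As $A$ is open, it follows that $W\sigma(A)\leq\int_{A'}(dd^cq)^n$. Since $A$ and $A'$ were arbitrary, $W\sigma\leq(dd^cq)^n$ on $B$.

Let $x\in D_f$ and $\epsilon>0$. Since $\theta+dd^cf\geq0$ at $x$, we can take $dd^cq$ slightly larger than this form at $x$. If $B$ is a small enough ball around $x$, we then have both $\theta+dd^cf\leq dd^cq$ and $(dd^cq)^n\leq(\theta+dd^cf)^n+\epsilon\omega^n$ on $B$. Therefore
$$W\sigma\leq\one_{D_f}\big((\theta+dd^cf)^n+\epsilon\omega^n\big).$$
Let $\epsilon\to0$ and use \eqref{muf}.
\end{proof}

\begin{proof}[Proof of Theorem A, upper bound]
Suppose that $N\tau_{N,k}^n/((n+1)k)\geq W>0$ along a subsequence. Choose $t_N\leq\tau_{N,k}$ with $Nt_N^n/((n+1)k)=W$. Then $(t_N,k_N)$-repulsive currents exist, and $t_N\to0$ because $k_N/N\to0$. Proposition \ref{density} with $f=0$ gives a probability measure $\sigma$ with $W\sigma\leq V\mu_0$. So $W\leq V$.
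\end{proof}

\section{Step 2: Collisions at one point}

Fix a point $p$ in the K\"ahler locus of $\alpha$. For $s\geq0$ we consider the envelope
$$v_{p,s}:=\sup\{u\in\PSH(X,\theta): u\leq0,\ \nu(u,p)\geq s\}.$$
If the family is nonempty, then the regularized supremum belongs to it, and so equals $v_{p,s}$.

\begin{lemma}\label{onepoint}
If $s^n<V$, then the family is nonempty and
$$\mu_0(\{v_{p,s}=0\})\geq1-\frac{s^n}{V}.$$
\end{lemma}

\begin{proof}
Let $\pi:Z\to X$ be the blow-up of $p$, with exceptional divisor $Y$, and let $\gamma_s:=\pi^*\alpha-s\{Y\}$. We first show that
\begin{equation}\label{volbound}
\vol(\gamma_s)\geq V-s^n\qquad\text{when } s^n<V.
\end{equation}
This is clear if $n=1$, so let $n\geq2$. Let $s_0$ be the largest $s$ for which $\gamma_s$ is pseudoeffective.

We check that for $0<s<s_0$, the class $\gamma_s$ is big and its K\"ahler locus meets $Y$. Take a K\"ahler current in $\alpha$ which is smooth near $p$. Add $s_1dd^c(\chi\log|z|^2)$, where $\chi$ is a cutoff function and $s_1\in(0,s)$ is small. Pulling back and subtracting $s_1[Y]$ gives a K\"ahler current in $\gamma_{s_1}$ which is smooth near $Y$. A positive current in $\gamma_{s_0}$ has generic Lelong number zero along $Y$, by the maximality of $s_0$. A convex combination of the two is a K\"ahler current in $\gamma_s$ with generic Lelong number zero along $Y$. Demailly's regularization \cite{Dem} does not increase Lelong numbers, so it gives such a current with analytic singularities.

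Since $\gamma_s|_Y=s\,c_1(\mathcal{O}_{\mathbb{P}^{n-1}}(1))$, Theorem \ref{WN} now gives
$$\frac{d}{ds}\vol(\gamma_s)\geq-ns^{n-1},\qquad0<s<s_0.$$
By continuity, $\vol(\gamma_s)\geq V-s^n$ on $[0,s_0]$. As $\vol(\gamma_{s_0})=0$ we have $s_0^n\geq V$, and \eqref{volbound} follows.

The map $T\mapsto\pi^*T-s[Y]$ is a bijection from the closed positive currents in $\alpha$ with Lelong number at least $s$ at $p$ onto the closed positive currents in $\gamma_s$. Under this map $v_{p,s}$ corresponds to a current with minimal singularities. So $v_{p,s}$ is locally bounded outside a proper analytic set containing $p$, and $\MA(v_{p,s})$ has total mass $\vol(\gamma_s)/V$.

Outside that analytic set, balayage on small balls in the open set $\{v_{p,s}<0\}$ stays within the defining family. Hence $\MA(v_{p,s})$ is carried by $\{v_{p,s}=0\}$. The lemma now follows from \eqref{contact} and \eqref{volbound}.
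\end{proof}

For $I\subseteq\{1,\dots,N\}$ we let
$$Z_{p,I}:=\{\x\in X^N: x_i=p\text{ for all } i\in I\}.$$

\begin{proposition}\label{LLN}
Let $0<\epsilon<1$ and $1\leq k\leq N/(n+1)$, and define $t>0$ by
$$t^n=(1-\epsilon)\frac{(n+1)Vk}{N}.$$
Then there is a $\theta_N$-psh function $U_p\leq0$ such that:
\begin{enumerate}
\item for all $I$, the Lelong number of $U_p$ at every point of $Z_{p,I}$ is at least $t(|I|-k)$;
\item $\mu_0^{\otimes N}(\{U_p<0\})\leq e^{-\epsilon^2k/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $t^n<V$. For $x\in D_0$ define
$$h_p(x):=\sup\{s\in[0,t]: v_{p,s}(x)=0\}.$$
The supremum is attained. Indeed, if $h_p(x)>0$ and $s$ increases to $h_p(x)$, then $v_{p,s}$ decreases to a $\theta$-psh function which vanishes at $x$ and has Lelong number at least $h_p(x)$ at $p$. Thus $\{h_p\geq s\}=\{v_{p,s}=0\}$ for $s\in[0,t]$.

Put $\xi:=1-h_p/t$, which takes values in $[0,1]$. By Lemma \ref{onepoint},
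$$\int\xi\,d\mu_0=\frac1t\int_0^t\mu_0(\{h_p<s\})\,ds\leq\frac{t^n}{(n+1)V}=\frac{(1-\epsilon)k}{N}.$$
Let $G:=\{\x\in D_0^N:\sum_i\xi(x_i)\leq k\}$. For $\lambda>0$ we have $e^{\lambda\xi}\leq1+(e^\lambda-1)\xi$, so Markov's inequality gives
$$1-\mu_0^{\otimes N}(G)\leq\exp\big((e^\lambda-1)(1-\epsilon)k-\lambda k\big).$$
With $e^\lambda=1/(1-\epsilon)$ the exponent is $k(\epsilon+\log(1-\epsilon))\leq-\epsilon^2k/2$.

For $\x\in G$ consider the function
$$w_{\x}(\y):=\sum_{i=1}^Nv_{p,h_p(x_i)}(y_i).$$
It is $\theta_N$-psh and nonpositive, and it vanishes at $\y=\x$. At any point of $Z_{p,I}$ its Lelong number is at least
$$\sum_{i\in I}h_p(x_i)=t|I|-t\sum_{i\in I}\xi(x_i)\geq t(|I|-k).$$
Let $U_p$ be the regularized supremum of the functions $w_{\x}$, $\x\in G$. It satisfies (1). It vanishes on $G$, which gives (2).
\end{proof}

\section{Step 3: Collisions at many points}

\begin{lemma}\label{union}
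Let $u_1,\dots,u_M\leq0$ be $\theta$-psh functions with
$$\sum_{a=1}^M\mu_0(\{u_a<0\})<1.$$
Then there is a $\theta$-psh function $w$ with $\sup w=0$ and $w\leq u_a$ for all $a$.
\end{lemma}

\begin{proof}
For $j\geq1$ let $u_{a,j}:=\max(u_a,P(0)-j)$ and $w_j:=P(\min_au_{a,j})$. All these functions have minimal singularities, and $\{u_{a,j}=0\}=\{u_a=0\}$. By \eqref{contact},
$$\MA(u_{a,j})(\{u_{a,j}<0\})=\mu_0(\{u_a<0\}).$$
If we had $\sup w_j<0$, then \eqref{roof} would give
$$1=\int_X\MA(w_j)\leq\sum_a\MA(u_{a,j})(\{u_{a,j}<0\})<1.$$
So $\sup w_j=0$ for all $j$. Hence $w_j$ decreases to a $\theta$-psh function $w$ with $\sup w=0$, and $w\leq u_a$ for all $a$.
\end{proof}

We want to apply the lemma on $(X^N,\theta_N)$. The contact set of the zero function is then $D_0^N$. One inclusion comes from the function $\sum_iP(0)(x_i)$, and the other from freezing all variables but one. Since $\theta_N^{nN}$ is a positive multiple of $(\theta^n)^{\otimes N}$, the corresponding probability measure \eqref{muf} is $\mu_0^{\otimes N}$. Applying Lemma \ref{union} to the functions $U_p$ therefore proves the following.

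\begin{proposition}\label{many}
Let $\epsilon$, $k$ and $t$ be as in Proposition \ref{LLN}. Let $\Gamma$ be a finite subset of the K\"ahler locus of $\alpha$ with $|\Gamma|<e^{\epsilon^2k/2}$. Then there is a $\theta_N$-psh function whose Lelong number at every point of $Z_{p,I}$ is at least $t(|I|-k)$, for all $p\in\Gamma$ and all $I$.
\end{proposition}

\section{Step 4: From a net to the diagonals}

A set $\Gamma\subseteq X$ is called an $\eta$-net if every point of $X$ is within distance $\eta$ of a point of $\Gamma$.

\begin{proposition}\label{net}
There are constants $\eta_0,C_0>0$, depending only on $(X,\omega,\theta)$, with the following property. Let $\Gamma$ be an $\eta$-net with $\eta\leq\eta_0$, let $|I|\geq2$, and let $a\geq0$. Suppose that $\Phi$ is $\theta_N$-psh and has Lelong number at least $a$ at every point of $Z_{p,I}$, for all $p\in\Gamma$. Then
$$\nu(\Phi,\Delta_I)\geq(1-C_0\eta)a-C_0N\eta^2.$$
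\end{proposition}

\begin{proof}
Below $C$ denotes constants that depend only on $(X,\omega,\theta)$. Every $p\in X$ is the center of a coordinate ball of a fixed radius, on which $\theta\leq C\,dd^c|z|^2$ and in which the metric is Euclidean at $p$. On $\{|z|\leq r\}$, the distance $d$ and the Euclidean distance then agree up to a factor $1+Cr$.

We may assume that $\Phi\leq0$. Fix $\lambda>\nu(\Phi,\Delta_I)$, and let
$$\ell(\x):=\max_{i,j\in I}d(x_i,x_j).$$
The function $\Phi-\lambda\log\ell^2$ is unbounded from above on $X^N\setminus\Delta_I$. Otherwise $\Phi$ would have Lelong number at least $\lambda$ at every point of $\Delta_I$. So the maximum of the upper semicontinuous function
$$\Phi-\lambda\log\max(\ell,r)^2$$
tends to infinity as $r\to0$. Since $\Phi\leq0$, we can fix $r>0$ so small that this function has a maximum point $\x$ with $\ell(\x)\leq\eta$.

Choose $p\in\Gamma$ such that $d(x_i,p)\leq2\eta$ for all $i\in I$, and form $\x(\zeta)$ in the chart centered at $p$. For $|\zeta|=2$ we have $\ell(\x(\zeta))\leq2(1+C\eta)\ell(\x)$, and the same inequality holds with $\max(\ell,r)$ in place of $\ell$. The maximality of $\x$ thus gives
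$$\max_{|\zeta|=2}\Phi(\x(\zeta))\leq\Phi(\x)+\lambda(\log4+C\eta).$$
On the other hand $\x(0)\in Z_{p,I}$, so Lemma \ref{dilation} with $R=2$ gives
$$\max_{|\zeta|=2}\Phi(\x(\zeta))\geq\Phi(\x)+a\log4-CN\eta^2.$$
Hence $\lambda\geq(1-C_0\eta)a-C_0N\eta^2$. Now let $\lambda$ decrease to $\nu(\Phi,\Delta_I)$.
\end{proof}

\begin{proof}[Proof of Theorem A, lower bound]
Let $N$ be large and put $\eta:=N^{-2}$. The K\"ahler locus is dense, so it contains an $\eta$-net $\Gamma$ with $|\Gamma|\leq N^{4n+1}$. Put
$$k':=k-1,\qquad\epsilon^2:=\frac{(8n+4)\log N}{k'},\qquad t^n:=(1-\epsilon)\frac{(n+1)Vk'}{N}.$$
For large $N$ we have $\epsilon\leq1/2$ and $1\leq k'\leq N/(n+1)$. Also $|\Gamma|<N^{4n+2}=e^{\epsilon^2k'/2}$.

Let $\Phi$ be given by Proposition \ref{many} with $k'$ in place of $k$, and let $t':=(1-C_0\eta)t$. By Proposition \ref{net}, for $|I|>k$,
$$\nu(\Phi,\Delta_I)\geq t'(|I|-k')-C_0N^{-3}=t'(|I|-k)+t'-C_0N^{-3}.$$
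Since $t^n\geq V/N$, we have $t'\geq C_0N^{-3}$ for large $N$. So $\theta_N+dd^c\Phi$ is $(t',k)$-repulsive. Therefore
$$\frac{N\tau_{N,k}(\alpha)^n}{(n+1)k}\geq V(1-C_0N^{-2})^n(1-\epsilon)\Big(1-\frac1k\Big)\geq V-C\sqrt{\frac{\log N}{k}},$$
and the right hand side tends to $V$.
\end{proof}

\section{Fekete points}

For the rest of the paper we fix a Vandermonde sequence. We abbreviate $F_N(g):=F_N(X,g)$. By definition, for every continuous $g$,
\begin{equation}\label{upper}
\Phi_N(\x)\leq NF_N(g)+\sum_ig(x_i)\qquad\text{on } X^N.
\end{equation}

\begin{proof}[Proof of Theorem B]
We begin with the case where $K=X$ and $f$ is smooth. By Proposition \ref{density} with $W=V$, every limit point $\sigma$ of the empirical measures satisfies $\sigma\leq\mu_f$. Both are probability measures, so $\delta_{\x^{(N)}}\to\mu_f$.

The function $s\mapsto F_N(sf)$ is convex and Lipschitz, uniformly in $N$, and it vanishes at $s=0$. If $\x$ is a Fekete configuration for $(X,sf)$, then $-\int f\,d\delta_{\x}$ is a subgradient at $s$. So for all $s$ outside a countable set, the derivatives exist and converge to $-\int f\,d\mu_{sf}$. By dominated convergence and \eqref{diff},
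\begin{equation}\label{limF}
\lim_{N\to\infty}F_N(f)=-\int_0^1\Big(\int_Xf\,d\mu_{sf}\Big)ds=-E(P(f)).
\end{equation}
Both $F_N$ and $E\circ P$ are $1$-Lipschitz for the supremum norm, so $F_N(f)\to-E(P(f))$ for all continuous $f$.

We turn to a general pair $(K,f)$, and write $\varphi:=P_K(f)$. Extend $f$ continuously to $X$ and let $f_j:=f+j\,d(\cdot,K)$. Then $F_N(K,f)\leq F_N(f_j)$ and $P(f_j)\leq\varphi$. If $u$ is $\theta$-psh with $u\leq f$ on $K$, and $\epsilon>0$, then upper semicontinuity gives $u-\epsilon\leq f_j$ for large $j$. Hence $P(f_j)$ increases to $\varphi$ almost everywhere, and
$$\limsup_{N\to\infty}F_N(K,f)\leq-E(\varphi).$$

Next let $g_j$ be continuous functions decreasing to $\varphi$. Every $\theta$-psh function $u$ satisfies $\sup_X(u-g_j)\leq\sup_K(u-f)$. Applying this to one variable of $\Phi_N$ at a time gives $F_N(g_j)\leq F_N(K,f)$. Since $P(g_j)$ decreases to $\varphi$, we get
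$$\liminf_{N\to\infty}F_N(K,f)\geq-E(\varphi).$$

Finally let $\sigma$ be a limit point of $\delta_{\x^{(N)}}$, where $\x^{(N)}$ are Fekete configurations for $(K,f)$. Evaluate \eqref{upper} at $\x^{(N)}$ and pass to the limit. This gives
$$-E(\varphi)+\int f\,d\sigma\leq-E(P(g))+\int g\,d\sigma\qquad\text{for all } g\in C(X).$$
So $E^*(\sigma)\leq E(\varphi)-\int f\,d\sigma<\infty$. By Theorem \ref{var}, $\sigma$ does not charge pluripolar sets. It is supported on $K$, so $\int\varphi\,d\sigma\leq\int f\,d\sigma$. Thus $\varphi$ attains the supremum in \eqref{Estar}, and $\sigma=\MA(\varphi)$.
\end{proof}

\section{The mean energy}

For a probability measure $\sigma$ with $L^2$ density we put
$$M_N(\sigma):=\frac1N\int_{X^N}\Phi_N\,d\sigma^{\otimes N}.$$
We will use repeatedly that integrating $\Phi_N$ against such measures, in all variables but one, gives a $\theta$-psh function of the remaining variable. We denote by $W_1$ the Wasserstein distance associated with $d$. It metrizes weak convergence of probability measures on $X$.

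\begin{lemma}\label{recovery}
If $E^*(\sigma)<\infty$, then there are smooth functions $g$ with $W_1(\mu_g,\sigma)$ arbitrarily small and
$$E(P(g))-\int g\,d\mu_g\leq E^*(\sigma).$$
\end{lemma}

\begin{proof}
Fix smooth functions $h_1,\dots,h_m$ and $\epsilon>0$. For $a\in\mathbb{R}^m$ write $g_a:=\sum_la_lh_l$. The function
$$a\mapsto E(P(g_a))-\int g_a\,d\sigma-\epsilon\sqrt{1+|a|^2}$$
is at most $E^*(\sigma)-\epsilon|a|$, so it has a maximum point $a$. Let $g:=g_a$. By \eqref{diff},
$$\int h_l\,d(\mu_g-\sigma)=\frac{\epsilon a_l}{\sqrt{1+|a|^2}},\qquad l=1,\dots,m.$$
So $\mu_g$ can be placed in any given weak neighbourhood of $\sigma$. Also $\int g\,d(\mu_g-\sigma)\geq0$, and hence
$$E(P(g))-\int g\,d\mu_g\leq E(P(g))-\int g\,d\sigma\leq E^*(\sigma).\qedhere$$
\end{proof}

\begin{proposition}\label{mean}
If $\sigma$ has $L^2$ density, then $M_N(\sigma)\to-E^*(\sigma)$.
\end{proposition}

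\begin{proof}
Integrating \eqref{upper} and using Theorem B gives $\limsup M_N(\sigma)\leq\int g\,d\sigma-E(P(g))$ for all continuous $g$. So $\limsup M_N(\sigma)\leq-E^*(\sigma)$.

By changing one factor at a time and using \eqref{L2}, we see that $M_N$ is Lipschitz in the $L^2$ norm of the density, uniformly in $N$. The same is true of $E^*$. For the lower bound we may therefore assume that $\sigma$ is a smooth positive volume form.

The operator $Lu:=dd^cu\wedge\omega^{n-1}/\sigma$ is elliptic, and symmetric in $L^2(\sigma)$. Its heat semigroup $H_\epsilon$ has a smooth, positive and symmetric kernel $\kappa_\epsilon$, with $\int\kappa_\epsilon(x,\cdot)\,d\sigma=1$. There is a constant $C\geq0$ such that $Lu\geq-C$ for all $\theta$-psh $u$. It follows that $H_\epsilon u\geq u-C\epsilon$ almost everywhere. The inequality then holds everywhere, since $H_\epsilon u$ is continuous and $u$ is quasi-psh.

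Let $G_N$ be the function obtained by applying $H_\epsilon$ to $\Phi_N$ in every variable. Then
\begin{equation}\label{heat}
G_N\geq\Phi_N-CN\epsilon,\qquad\frac1N\int G_N\,d\sigma^{\otimes N}=M_N(\sigma).
\end{equation}
As a function of any one variable, $G_N$ has the form $H_\epsilon u$ with $u$ $\theta$-psh. By \eqref{L2} and the smoothness of $\kappa_\epsilon$, it is Lipschitz in that variable, with a constant $C_\epsilon$ independent of $N$. Now $G_N$ is symmetric, and the $W_1$-distance between two empirical measures of $N$ points is attained by a permutation. Hence
$$\frac1N|G_N(\x)-G_N(\y)|\leq C_\epsilon W_1(\delta_{\x},\delta_{\y}).$$
Integrating over $\y$ and using \eqref{heat}, we get for every $\x\in X^N$ that
$$M_N(\sigma)\geq\frac1N\Phi_N(\x)-C\epsilon-C_\epsilon W_1(\delta_{\x},\sigma)-C_\epsilon\int W_1(\sigma,\delta_{\y})\,d\sigma^{\otimes N}(\y).$$
The last term tends to zero by the law of large numbers.

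Take $g$ as in Lemma \ref{recovery}, and let $\x$ be a Fekete configuration for $(X,g)$. By Theorem B we have $\delta_{\x}\to\mu_g$, and
$$\frac1N\Phi_N(\x)=F_N(g)+\int g\,d\delta_{\x}\to-E(P(g))+\int g\,d\mu_g\geq-E^*(\sigma).$$
Thus
$$\liminf_{N\to\infty}M_N(\sigma)\geq-E^*(\sigma)-C\epsilon-C_\epsilon W_1(\mu_g,\sigma).$$
Let first $W_1(\mu_g,\sigma)\to0$, and then $\epsilon\to0$.
\end{proof}

Now let $\mu$ be a smooth positive volume form of mass one, and let $h$ be a smooth real function with $\int h\,d\mu=0$ and $|h|\leq1$. Put $\mu^s:=(1+sh)\mu$ for $|s|\leq1/2$. Then $M_N(\mu^s)$ is a polynomial in $s$.

\begin{proposition}\label{semiconvex}
There is a constant $C$, independent of $N$, such that
$$\frac{d^2}{ds^2}M_N(\mu^s)\geq-C\qquad\text{for } |s|\leq1/2.$$
\end{proposition}

\begin{proof}
Solve $dd^cg\wedge\omega^{n-1}=h\mu$ with $g$ smooth. Define a smooth vector field $v=v_s$ of type $(1,0)$ by
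$$v(\psi)\,\mu^s=\frac{i}{2\pi}\partial\psi\wedge\bar\partial g\wedge\omega^{n-1}.$$
By Stokes' theorem, and since $h$ is real,
\begin{equation}\label{parts}
\int v(\psi)\,d\mu^s=\int\bar v(\psi)\,d\mu^s=-\int\psi h\,d\mu
\end{equation}
for all smooth $\psi$, and hence for all distributions.

For a current $T=\frac{i}{2\pi}\sum T_{a\bar b}\,dz_a\wedge d\bar z_b$ and smooth $(1,0)$ vector fields $w,w'$, we write $T(w,w'):=\sum T_{a\bar b}w_a\overline{w'_b}$. Let $v^{(i)}$ be the field $v$ acting in the $i$th factor of $X^N$. Apply the positivity of $T_N$ to $\sum_iv^{(i)}$, integrate against $(\mu^s)^{\otimes N}$, and divide by $N$. By symmetry we obtain
$$0\leq\int T_N(v^{(1)},v^{(1)})\,d(\mu^s)^{\otimes N}+(N-1)\int T_N(v^{(1)},v^{(2)})\,d(\mu^s)^{\otimes N}.$$

The first term equals $\int_XS(v,v)\,d\mu^s$, where $S\in\alpha$ is the closed positive current obtained by averaging $T_N$ over $x_2,\dots,x_N$. The mass of $S$ depends only on $\alpha$, so this term is at most a constant $C$ independent of $N$ and $s$.

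The form $\theta_N$ has no mixed terms, so $T_N(v^{(1)},v^{(2)})=v^{(1)}\overline{v^{(2)}}\Phi_N$. By \eqref{parts}, the second term equals
$$(N-1)\int\Phi_N\,d\big(h\mu\otimes h\mu\otimes(\mu^s)^{\otimes(N-2)}\big)=\frac{d^2}{ds^2}M_N(\mu^s).\qedhere$$
\end{proof}

\section{Proof of Theorems C and D}

\begin{proof}[Proof of Theorem C]
Let $\varphi$ be a solution of $\MA(\varphi)=\mu$ with minimal singularities, so that $S_\mu=\theta+dd^c\varphi$. Let
$$\varphi_N:=\int_{X^{N-1}}\Phi_N(\,\cdot\,,\x')\,d\mu^{\otimes(N-1)}(\x').$$
Take $h$ and $\mu^s$ as above. By symmetry, the derivative of $M_N(\mu^s)$ at $s=0$ is $\int\varphi_Nh\,d\mu$. So Proposition \ref{semiconvex} gives
$$s\int\varphi_Nh\,d\mu\leq M_N(\mu^s)-M_N(\mu)+Cs^2.$$
By Theorem \ref{var} we have $E^*(\mu)=E(\varphi)-\int\varphi\,d\mu$, while $E^*(\mu^s)\geq E(\varphi)-\int\varphi\,d\mu^s$. Together with Proposition \ref{mean} this yields
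$$\limsup_{N\to\infty}\,s\int\varphi_Nh\,d\mu\leq E^*(\mu)-E^*(\mu^s)+Cs^2\leq s\int\varphi h\,d\mu+Cs^2.$$
Divide by $|s|$ and let $s\to0$ from both sides. We get $\int\varphi_Nh\,d\mu\to\int\varphi h\,d\mu$. By scaling, this holds for every smooth $h$ of mean zero.

If $\chi$ is a smooth real $(n-1,n-1)$-form, then $dd^c\chi=h\mu$ for such an $h$. Hence
$$\int_X(S_N-S_\mu)\wedge\chi=\int_X(\varphi_N-\varphi)h\,d\mu\to0.\qedhere$$
\end{proof}

Corollary A follows by combining Theorems A and C.

\begin{proof}[Proof of Theorem D]
Put $J:=\beta E^*+\Ent_\mu$. This functional is lower semicontinuous and convex on the compact set of probability measures, and it is strictly convex where it is finite. For $f\in C(X)$ let
$$\Lambda_N(f):=\frac1N\log\int_{X^N}e^{\beta\Phi_N+\sum_if(x_i)}d\mu^{\otimes N},\qquad\Lambda(f):=\max_\sigma\Big(\int f\,d\sigma-J(\sigma)\Big).$$
We claim that $\Lambda_N(f)\to\Lambda(f)$. Both sides are $1$-Lipschitz in $f$, so we may assume that $f$ is smooth.

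Let $\varphi$ solve $\MA(\varphi)=e^{\beta\varphi+f}\mu$, and call this probability measure $\sigma_f$. It has bounded density. Every $\sigma$ with $J(\sigma)<\infty$ satisfies
$$E^*(\sigma)\geq E(\varphi)-\int\varphi\,d\sigma,\qquad\Ent_\mu(\sigma)\geq\int(\beta\varphi+f)\,d\sigma.$$
Both are equalities for $\sigma=\sigma_f$, the first one by Theorem \ref{var}. So $\Lambda(f)=-\beta E(\varphi)$, and the maximum is attained at $\sigma_f$.

Jensen's inequality with respect to $\sigma_f^{\otimes N}$, together with Proposition \ref{mean}, gives
$$\Lambda_N(f)\geq\beta M_N(\sigma_f)-\beta\int\varphi\,d\sigma_f\longrightarrow-\beta E(\varphi).$$
Conversely, let $g\geq\varphi$ be continuous. Then $P(g)\geq\varphi$, so \eqref{upper} and Theorem B give
$$\limsup_{N\to\infty}\Lambda_N(f)\leq-\beta E(\varphi)+\log\int_Xe^{\beta g+f}d\mu.$$
The last term tends to zero as $g$ decreases to $\varphi$. This proves the claim.

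By strict convexity, the maximum defining $\Lambda(f)$ is attained at a single measure for every $f\in C(X)$. So the continuous convex functional $\Lambda$ is G\^ateaux differentiable. We can thus apply the G\"artner--Ellis theorem \cite[Corollary 4.6.14]{DZ}. It says that an exponentially tight sequence of laws, whose limiting logarithmic moment generating function is finite and G\^ateaux differentiable, satisfies a large deviation principle with the Legendre transform of that function as rate. Our laws live on a compact set, and the limiting function is $\Lambda-\Lambda(0)$. Its Legendre transform is $J-\min J$. Taking $f=0$ above shows that this vanishes exactly at $\MA(\varphi_\beta)$.

In particular the measures $\rho_N\mu=\int\delta_{\x}\,d\mathbb{P}_N$ converge weakly to $e^{\beta\varphi_\beta}\mu$. The functions
$$u_N:=\beta^{-1}\log\rho_N=\beta^{-1}\log\Big(Z_N^{-1}\int e^{\beta\Phi_N(\,\cdot\,,\x')}d\mu^{\otimes(N-1)}(\x')\Big)$$
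are $\theta$-psh and satisfy $\int e^{\beta u_N}d\mu=1$. Hence $\int u_N\,d\mu\leq0\leq\sup u_N$. So they are uniformly bounded from above, and relatively compact in $L^1$. Any limit point $u$ satisfies $e^{\beta u}\mu=e^{\beta\varphi_\beta}\mu$, and therefore $u=\varphi_\beta$.
\end{proof}

\end{document}
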